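\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\del}{\partial}
\newcommand{\cp}{\overline{\partial}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\hM}{\hat M}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Vaisman's conjecture for LCK manifolds of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

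\begin{document}

\begin{abstract}
We prove that a compact complex manifold of dimension at least two with a locally conformally K\"ahler metric of rank one is not homotopy equivalent to a compact K\"ahler manifold. The same holds in any rank if the twisted Dolbeault group $H^{0,2}$ of the Lee class vanishes. The proof fills in the small end of the K\"ahler cover, without assuming that the metric has a potential.
\end{abstract}

\maketitle

\section{Introduction}

A Hermitian form $\Omega$ on a complex manifold is locally conformally K\"ahler (LCK) if $d\Omega=\theta\wedge\Omega$ for a closed one-form $\theta$, the Lee form. It is strict if $\theta$ is not exact, and of rank one if the periods of $\theta$ form an infinite cyclic group. In 1980, Vaisman \cite{v80} proved that a compact strict LCK manifold of dimension at least two has no K\"ahler metric. He conjectured that the reason is topological: a compact LCK manifold satisfying all the topological restrictions of compact K\"ahler manifolds should admit a K\"ahler metric (see also \cite{do} and \cite[Section~5.1]{kk}). We take this to mean that a compact strict LCK manifold never has the homotopy type of a compact K\"ahler manifold.

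The conjecture holds for surfaces, for Vaisman manifolds \cite{v82}, for LCK manifolds with potential \cite{ov} and for Kato manifolds, because in each case $b_1$ is odd. The stronger guess that some Betti number of odd degree is always odd was disproved by Oeljeklaus and Toma \cite{ot}. Kokarev and Kotschick \cite{kk} found restrictions on the fundamental group, under an additional differential condition on $\theta$. Recently, Pan, Sheng and You \cite{psy} and Gentili and Otiman \cite{go} extended Vaisman's theorem from K\"ahler metrics to balanced ones. Their obstruction concerns the given complex structure, and not the homotopy type.

Our main result (Theorem~\ref{main}) proves the conjecture, in every dimension, for all LCK metrics of rank one. It also proves it in arbitrary rank when $H^{0,2}(M,L_\theta)=0$, a condition which holds for all but a discrete set of multiples of any Lee class (Theorem~\ref{generic}). We do not obtain the full conjecture: the case of a Lee class of rank at least two with $H^{0,2}(M,L_\theta)\neq0$ remains open.

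The obstruction is a failure of the hard Lefschetz property. Under a condition on the twisted Betti numbers, which holds for every K\"ahler homotopy type, we show that in rank one and dimension $n\geq3$
\[
[\theta]\cup x\cup h^{n-1}=0\qquad\text{for all }x\in H^1(M,\RR),\ h\in H^2(M,\RR)
\]
(Theorem~\ref{cup}). Restrictions of this kind are known for links of isolated singularities and for boundaries of Stein spaces \cite{dh}, \cite{bun}, \cite{pp}. A general LCK manifold comes with no pseudoconvex hypersurface to which they could be applied. We show that the small end of its K\"ahler cover can nevertheless be replaced by a compact piece (Theorem~\ref{fill}).

Our use of twisted Dolbeault cohomology parallels an argument of Istrati \cite{i}. She showed that on a Vaisman manifold the harmonic forms of the twisted Dolbeault Laplacian are homogeneous under the anti-Lee flow, with a weight fixed by the twist, and used this to remove the obstruction to the existence of a potential. We have no flow, but the deck group still gives a notion of weight, and the K\"ahler Laplacian of the cover turns out to be invertible for most weights. This removes the obstruction to a holomorphic line bundle whose curvature is asymptotic to the K\"ahler form. The sections of this bundle take the place of the potential.

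For LCK manifolds with potential, the generic vanishing of twisted Dolbeault cohomology is due to Ornea, Verbitsky and Vuletescu \cite{ovv}. We also borrow the Fourier transform on periodic ends from Taubes \cite{ta}, peak sections from Tian \cite{ti}, the cut-off argument of the Skoda--El Mir theorem from \cite{si}, and the $L^2$ Lefschetz argument from Gromov \cite{gr}.

Section~\ref{SecDef} contains the definitions and the topological preliminaries, and Section~\ref{SecDol} the vanishing theorem. The line bundle is constructed in Section~\ref{SecLine} and the filling in Section~\ref{SecFill}. In Section~\ref{SecCup} we study cup products, and in Section~\ref{SecMain} we prove the main result.

\subsection*{Notation}
$M$ is a compact connected complex manifold of dimension $n\geq2$, and $(\Omega,\theta)$ is a strict LCK structure on it, with Riemannian metric $g$. Forms on $M$ are identified with their pull-backs to a cover. Unless we say otherwise, pointwise norms and the symbol $O(\cdot)$ refer to $g$, and cohomology has real coefficients. The letters $C$ and $\delta$ denote positive constants which may change from line to line.

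\section{LCK structures}\label{SecDef}

Let $\hM$ be the smallest cover of $M$ on which $\theta$ is exact, and let $\Gamma$ be its deck group. The \emph{rank} of the LCK structure is the rank of $\Gamma$. Write $\theta=-d\rho$ on $\hM$. Then $\omega=\e^\rho\Omega$ is a K\"ahler form, and $\gamma^*\rho=\rho+\ell(\gamma)$ for an injective homomorphism $\ell:\Gamma\to\RR$.

\begin{definition}
A form $\alpha$ on $\hM$ has \emph{weight} $w\in\CC$ if $\gamma^*\alpha=\e^{w\ell(\gamma)}\alpha$ for all $\gamma\in\Gamma$.
\end{definition}

Thus $\omega$ has weight $1$. For a closed complex one-form $\eta$ on $M$, let $H^k(M,L_\eta)$ and $H^{p,q}(M,L_\eta)$ be the cohomology groups of $d_\eta=d-\eta\wedge\cdot$ and of $\cp_\eta=\cp-\eta^{0,1}\wedge\cdot$, and put $b_k(\eta)=\dim H^k(M,L_\eta)$. Multiplication by $\e^{w\rho}$ identifies $d_{w\theta}$ and $\cp_{w\theta}$ with $d$ and $\cp$ on forms of weight $w$.

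\begin{fact}[\cite{ga}]\label{Fgau}
There is a positive function $f$ on $M$ with $\del\cp(f\Omega^{n-1})=0$. The image of $u\mapsto i\del\cp u\wedge f\Omega^{n-1}$ consists of the top degree forms with zero integral.
\end{fact}

In particular, $G=f\e^{(1-n)\rho}$ is a positive harmonic function on $(\hM,\omega)$, of weight $1-n$.

\subsection{K\"ahler homotopy types}

\begin{definition}
The LCK structure is \emph{non-resonant} if, for every $k$, the function $w\mapsto b_k(w\theta)$ is constant on $\{\Re w\neq0\}$.
\end{definition}

\begin{fact}[\cite{ar}, \cite{wa}]\label{Fjump}
For a compact K\"ahler manifold $N$ and integers $k,m$, the set of characters $\chi:\pi_1(N)\to\CC^*$ with $\dim H^k(N,\CC_\chi)\geq m$ is a finite union of unitary translates of algebraic subtori.
\end{fact}

\begin{lemma}\label{jump}
Suppose that $M$ is homotopy equivalent to a compact K\"ahler manifold. Let $V\subset H^1(M)$ be the smallest rationally defined subspace containing $[\theta]$. Then the LCK structure is non-resonant, and each $b_k$ is constant near $[\theta]$ in $V$.
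\end{lemma}

\begin{proof}
Fix $w$ with $\Re w\neq0$. The character of $w\theta$ lies in a unitary translate of a subtorus $T$, on which $b_k\geq b_k(w\theta)$. Write $T=\exp(\mathfrak t\otimes\CC)$, with $\mathfrak t\subset H^1(M)$ rationally defined. Taking moduli of characters gives $[\theta]\in\mathfrak t$. Hence $V\subset\mathfrak t$, and the translate is $T$ itself. So $b_k(w\theta)$ is the minimum of $b_k$ on $V\otimes\CC$. This proves the first assertion, and the second follows by upper semicontinuity.
\end{proof}

\subsection{Structures of rank one}\label{rankone}

Suppose that $\Gamma$ is generated by one element $\gamma$, with $\ell:=\ell(\gamma)>0$. Then $\rho$ is proper. We write $\Sigma_s=\{\rho=s\}$, $\hM_{>s}=\{\rho>s\}$, and so on. A primitive class in $H^1(M,\ZZ)$ is dual to a connected hypersurface. After a conformal change, we may therefore assume that $\Sigma_0$ is a connected regular level. Then $W=\{0\leq\rho\leq\ell\}$ is connected too. We fix $0<\ep<\frac12\min(1,\ell)$ such that $[-\ep,\ep]$ consists of regular values.

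\begin{lemma}\label{cochains}
Suppose that the LCK structure has rank one and is non-resonant.
\begin{enumerate}
\item[(a)] There is a closed real two-form $\sigma$ with compact support such that
\[
\omega=\sum_{k\in\ZZ}\e^{k\ell}(\gamma^{-k})^*\sigma.
\]
\item[(b)] For $s\in\ell\ZZ$, let $R_s$ be the image of $H^\bullet(\hM)\to H^\bullet(\Sigma_s)$. Every class in $R_s$ is the restriction of a closed form on $\hM$ which grows at most polynomially in $|\rho|$.
\item[(c)] There is $D\in\ell\ZZ_{>0}$ such that $R_s$ is also the image of $H^\bullet(\{|\rho-s|<D\})$, for all $s\in\ell\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift a triangulation of $M$ to $\hM$. The real chain complex is free of finite rank over the principal ideal domain $A=\RR[\gamma^{\pm1}]$. It is therefore a direct sum of complexes $A$ and $A\xrightarrow{p}A$, with $p\neq0$. The twisted Betti numbers jump exactly at the roots of the polynomials $p$, so these roots have modulus one.

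In this basis, a cochain is a finite collection of sequences indexed by $\ZZ$. It is a cocycle if and only if each sequence attached to the target of a map $p$ satisfies the linear recurrence defined by $p$. Such sequences grow polynomially. The other sequences are unconstrained. We pass from forms to cochains by integration, and back by Whitney's map \cite{wh}, built from a $\Gamma$-invariant smooth partition of unity. Both maps are local and equivariant. They induce inverse isomorphisms in cohomology, also for forms of a fixed weight.

The sequences of $\omega$ are multiples of $(\e^{k\ell})_k$. Since $\e^\ell$ is not a root of any $p$, the constrained ones vanish. Keeping only the terms with $k=0$, we get a closed form $\sigma'$ with compact support such that $\omega=\sum\e^{k\ell}(\gamma^{-k})^*\sigma'+d\beta$, with $\beta$ of weight one. If $\chi$ has compact support and $\sum\chi\circ\gamma^{-k}=1$, then $\sigma=\sigma'+d(\chi\beta)$ satisfies (a).

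For (b), truncate the unconstrained sequences of a cocycle far from $\Sigma_s$.

Finally, the kernel of $H_\bullet(\Sigma_0)\to H_\bullet(\hM)$ has finite dimension, so it already maps to zero in some $H_\bullet(\{|\rho|<D\})$. Duality and translation by $\Gamma$ give (c).
\end{proof}

\section{Twisted Dolbeault cohomology}\label{SecDol}

The following result holds in any rank.

\begin{theorem}\label{generic}
For all $w$ outside a closed discrete subset of $\CC$, one has
\[
H^{p,0}(M,L_{w\theta})=H^{0,p}(M,L_{w\theta})=0,\qquad 0\leq p\leq n.
\]
\end{theorem}

\begin{proof}
The function $\psi=\frac{1}{1-n}\log G$ differs from $\rho$ by a function on $M$. Since $G$ is harmonic and not constant, $\operatorname{tr}_\Omega i\del\cp\psi$ is non-negative and not identically zero. By Fact~\ref{Fgau}, we may add to $\psi$ a function on $M$ so that $\operatorname{tr}_\Omega i\del\cp\psi\geq\delta$.

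Let $\alpha\neq0$ be a holomorphic $p$-form of real weight $w$. The function $\log|\alpha|^2-2w\psi$ descends to $M$, and at a maximum point we get $0\geq-C-2w\delta$ if $w<0$. Here $C$ only depends on the curvature of $g$. So $H^{p,0}(M,L_{w\theta})=0$ for $w\ll0$. By Grauert's semicontinuity theorem, the set of $w\in\CC$ where this group is non-zero is analytic. It is therefore discrete.

Let $\Delta$ be the $\cp$-Laplacian of the K\"ahler metric $\omega$. Both $\cp^*$ and $\Delta$ lower the weight by one. Let $\alpha$ be a $(p,0)$-form of weight $w$, with $2\Re w=p+1-n$. Then $|\cp\alpha|_\omega^2\,\omega^n$ is $\Gamma$-invariant, and Stokes' theorem on $M$ gives
\[
\int_M\langle\Delta\alpha,\alpha\rangle_\omega\,\omega^n=\int_M|\cp\alpha|^2_\omega\,\omega^n.
\]
Thus the harmonic $(p,0)$-forms of such a weight are holomorphic, and $\Delta$ is injective for some $w$ on this line. The operators $\e^{(1-w)\rho}\Delta\e^{w\rho}$ on $M$ are elliptic of index zero and depend holomorphically on $w$. By the analytic Fredholm theorem, $\Delta$ is bijective from $(p,0)$-forms of weight $w$ to those of weight $w-1$, for $w$ outside a discrete set. Since $\omega$ is K\"ahler, $\Delta$ is a real operator, so the same holds for $(0,p)$-forms.

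Suppose that $w+1$ avoids these discrete sets. A $\cp$-closed $(0,p)$-form $\alpha$ of weight $w$ can then be written as $\Delta\beta$, with $\beta$ of weight $w+1$. From $\Delta\cp\beta=\cp\alpha=0$ we get $\cp\beta=0$. Hence $\alpha=\cp(\cp^*\beta)$, and $\cp^*\beta$ has weight $w$.
\end{proof}

Suppose now that the rank is one. Call $t\in\RR$ \emph{regular} if all the groups in Theorem~\ref{generic} vanish on the line $\Re w=t$. These groups only depend on $\e^{w\ell}$, so the non-regular numbers form a discrete set. For forms on $\hM$, put
\[
\|\alpha\|_t^2=\int_{\hM}|\alpha|^2\e^{-2t\rho}\,\Omega^n,
\]
and let $\cp^*_t$ be the corresponding adjoint of $\cp$.

\begin{corollary}\label{gap}
If $t$ is regular, then $\|\alpha\|_t\leq C(\|\cp\alpha\|_t+\|\cp^*_t\alpha\|_t)$ for all compactly supported forms $\alpha$ of type $(p,0)$ or $(0,p)$.
\end{corollary}

\begin{proof}
For $w=t+iy$, the form $\alpha_w=\sum_k\e^{kw\ell}(\gamma^{-k})^*\alpha$ has weight $w$. The map $\alpha\mapsto\alpha_w$ commutes with $\cp$ and $\cp_t^*$. By Parseval's identity, $\|\alpha\|_t^2$ is the average of $\int_M|\alpha_w|^2\e^{-2t\rho}\Omega^n$ over $y\in[0,2\pi/\ell]$. By Hodge theory on $M$, the lowest eigenvalue of $\cp\cp_t^*+\cp_t^*\cp$ on forms of weight $w$ and of the given type is positive. It is continuous in $y$, hence bounded from below.
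\end{proof}

\section{A line bundle on the K\"ahler cover}\label{SecLine}

In Sections~\ref{SecLine}--\ref{SecCup}, the LCK structure has rank one and is non-resonant. With $\sigma$ as in Lemma~\ref{cochains}, the form
\begin{equation}\label{tame}
\varpi=\sum_{k\in\ZZ}\e^{kt\ell}(\gamma^{-k})^*\sigma
\end{equation}
is closed and has weight $t$. On $W$ it tends to $\omega$ as $t\to1$. We fix a regular $t\in(0,1)$ so close to $1$ that $\varpi^{1,1}\geq\delta\e^{t\rho}\Omega$.

\begin{lemma}\label{bundle}
There is a Hermitian holomorphic line bundle $\LL$ on $\hM$ whose curvature form $c$ satisfies, with all derivatives,
\[
c=O(\e^{t\rho})\ \text{ on }\hM_{\leq0},\qquad c=\omega+O(\e^{t\rho})\ \text{ on }\hM_{\geq0}.
\]
For $\rho\ll0$, it has a smooth unitary trivialisation with connection form $O(\e^{t\rho})$. In particular, $c$ is exact there.
\end{lemma}

\begin{proof}
Write $\sigma$ as a finite sum $\sum r_j\sigma_j$, where $r_j\in\RR$ and the $\sigma_j$ are closed compactly supported forms with classes in $2\pi H^2_c(\hM,\ZZ)$. Each $\sigma_j$ is the curvature of a Hermitian line bundle with connection, trivial outside a compact set. Taking a locally finite tensor product, we obtain a bundle $(\LL,\nabla_0)$, trivial for $\rho\ll0$, with curvature
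\[
c_0=\sum_{k\geq0}\sum_j\lfloor r_j\e^{k\ell}\rfloor(\gamma^{-k})^*\sigma_j.
\]
On $\hM_{\geq0}$, the form $c_0-\omega$ is bounded with all its derivatives. Since $\omega$ has type $(1,1)$, the $\cp$-closed form $c_0^{0,2}$ is bounded in the same sense, and it vanishes for $\rho\ll0$. Thus $\|c_0^{0,2}\|_t<\infty$.

As $g$ is complete, Corollary~\ref{gap} gives a $(0,1)$-form $\beta$ with $\cp\beta=c_0^{0,2}$, $\cp_t^*\beta=0$ and $\|\beta\|_t<\infty$. By local elliptic estimates, $\beta=O(\e^{t\rho})$ with all derivatives. The unitary connection $\nabla_0+i(\beta+\overline\beta)$ has curvature $c=c_0-d(\beta+\overline\beta)$, of type $(1,1)$. It defines the holomorphic structure.
\end{proof}

Let $\HH$ be the Hilbert space of holomorphic sections $s$ of $\LL$ with $\|s\|_t<\infty$.

\begin{proposition}\label{sections}
\begin{enumerate}
\item[(a)] If $s\in\HH$ has norm one, then $|s|^2\leq C\e^{2t\rho}$ on $\hM_{\leq0}$ and $|s|^2\leq C\e^{(n+2)\rho}$ on $\hM_{\geq0}$.
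\item[(b)] $\HH$ has infinite dimension. There is $a_0$ such that $\HH$ generates the $1$-jets at each point of $\hM_{\geq a_0}$, and separates any two points $x\neq y$ of $\hM_{\geq a_0}$ with $|\rho(x)-\rho(y)|\leq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in\hM$, put $\kappa=\max(1,\e^{\rho(x)})$. Use coordinates $z$ centred at $x$, on a ball of fixed radius, lifted from a finite atlas of $M$. The function $|s|^2\e^{C\kappa|z|^2}$ is plurisubharmonic. The mean value inequality on a ball of radius $\delta\kappa^{-1/2}$ gives (a).

We next show that $\cp$ has closed range on the $L^2$ sections of $\LL$. For a compactly supported $\LL$-valued $(0,1)$-form $\alpha$, put $Q(\alpha)=\|\cp\alpha\|_t^2+\|\cp^*_t\alpha\|_t^2$. If $\alpha$ is supported where $\rho\ll0$, then $Q(\alpha)\geq\delta\|\alpha\|_t^2$ by Corollary~\ref{gap}, since the connection form tends to zero. The same holds where $\rho\gg0$, by the Bochner--Kodaira--Nakano inequality for Hermitian metrics \cite[Section~1.4]{mm}. Indeed, there $c\geq\frac12\e^\rho\Omega$, while $\del\cp\rho$ and the torsion and curvature of $g$ are bounded. A partition of unity now gives
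\[
\|\alpha\|_t^2\leq C\Big(Q(\alpha)+\int_K|\alpha|^2\Omega^n\Big)
\]
for a fixed compact set $K$. On a complete manifold, this estimate implies the closed range \cite[Section~3.1]{mm}. So the orthogonal projection $P$ onto $\HH$ satisfies $\|s-Ps\|_t\leq C\|\cp s\|_t$.

Let $\rho(x)$ be large. Near $x$, the form $c/\kappa$ is uniformly positive and bounded with all derivatives. Choose a potential and remove the pluriharmonic terms of its Taylor expansion up to order two. This gives, on a ball of fixed radius, a holomorphic frame $e$ with
\[
\e^{-C\kappa|z|^2}\leq|e|^2\leq\e^{-\delta\kappa|z|^2}.
\]
Let $\chi$ be a fixed cut-off function in this ball, let $z_0=1$, and put $s_j=P(\chi z_je)$ for $0\leq j\leq n$. Then $\|s_j-\chi z_je\|_t=O(\e^{-\delta\kappa})$, whereas $\|\chi e\|_t\geq\kappa^{-C}$. Letting $x$ go to infinity, we see that $\dim\HH=\infty$.

On $\{|z|\leq2\kappa^{-1/4}\}$ we have $|e|\geq\e^{-C\sqrt\kappa}$. By Cauchy's estimates, $s_j/e$ is then $C^1$-close to $z_j$ on $\{|z|\leq\kappa^{-1/4}\}$. So $\HH$ generates the $1$-jets at $x$ and separates the points of this smaller ball. If $y$ is outside it and $|\rho(x)-\rho(y)|\leq1$, the mean value inequality at $y$ gives $|s_0(y)|=O(\e^{-\delta\sqrt\kappa})$, while $|s_0(x)|$ is close to $1$. Thus, if neither of $x,y$ lies in the smaller ball of the other, the sections $s_0$ attached to $x$ and to $y$ separate them.
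\end{proof}

\section{Filling the small end}\label{SecFill}

\begin{definition}
A \emph{filling} is a connected normal complex space $Y$ containing some $\hM_{>a}$ as an open subset, such that $Y_{\leq s}:=Y\setminus\hM_{>s}$ is compact for all $s\geq a$. A filling $Z$ \emph{dominates} $Y$ if there is a holomorphic map $Z\to Y$ which, for large $s$, is the identity on $\hM_{>s}$ and sends $Z_{\leq s}$ to $Y_{\leq s}$. We write $Y^\gamma$ for the space $Y$ with the inclusion of the end precomposed with $\gamma$, so that $Y^\gamma_{\leq s}=Y_{\leq s+\ell}$.
\end{definition}

In this section we prove the following result.

\begin{theorem}\label{fill}
There is a smooth filling $Y$ with a K\"ahler form $\omega_Y$ such that
\[
\omega_Y=c+(n+3)\,i\del\cp\rho=\omega+O(\e^{t\rho})
\]
on some $\hM_{>b}$. Moreover, $Y$ and $Y^\gamma$ are dominated by a common smooth filling.
\end{theorem}

We first work in a slightly more general setting. Let $s_0,\ldots,s_m$ be holomorphic sections of a Hermitian line bundle on $\hM$ whose curvature $c'$ is $O(\e^{t\rho})$ on $\hM_{\leq0}$. Let $B$ be their common zero set, let $\Phi:\hM\setminus B\to\PP^m$ be the induced map, and put $u=\log\sum|s_j|^2$. Fix $a\in\ell\ZZ$, and let $S=\{|\rho-a|<\ep\}$. We assume that
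\begin{equation}\label{hyp}
u\to-\infty\text{ as }\rho\to-\infty,\qquad B\cap\overline S=\emptyset,\qquad\Phi\text{ embeds }\overline S.
\end{equation}
For $|s|\leq\ep$, let $V_s\subset\PP^m$ be the closure of $\Phi(\hM_{<a+s}\setminus B)$, and let $U_s=\PP^m\setminus\Phi(\Sigma_{a+s})$.

\begin{fact}[King \cite{ki}]\label{Fking}
A closed, positive, locally rectifiable current of bidimension $(n,n)$ on a complex manifold is a locally finite sum of currents of integration on $n$-dimensional analytic subsets, with positive integer coefficients.
\end{fact}

\begin{lemma}\label{mass}
$V_s\cap U_s$ is an analytic subset of $U_s$ of pure dimension $n$. Its volume is bounded in terms of $c'$, $a$ and the $C^2$ norm of $u$ on $\overline S$.
\end{lemma}

\begin{proof}
Put $X=\hM_{<a+\ep}$ and $\beta=\Phi^*\omega_{FS}=c'+i\del\cp u$. After multiplying the form \eqref{tame} by a constant, we have $\varpi^{1,1}\geq c'$ on $X$. Fix a smooth convex function $f$ which is constant on $(-\infty,-4]$, is the identity on $[-1,\infty)$, and has $f',f''>0$ on $[-3,-2]$. For large $j$, the function $u_j=jf(u/j)$ is smooth on $\hM$. It equals $u$ near $\overline S$, and it is constant for $\rho\ll0$. Since $0\leq f'\leq1$,
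\[
A_j:=\varpi^{1,1}+i\del\cp u_j\geq f'(u/j)\,\beta+\tfrac1jf''(u/j)\,i\del u\wedge\cp u\geq0.
\]
The forms $(\varpi^{2,0}\wedge\varpi^{0,2})^k\wedge A_j^{n-2k}$ are non-negative, so
\[
\int_XA_j^n\leq\int_X(\varpi+i\del\cp u_j)^n.
\]
By Stokes' theorem, the right hand side is $\int_X\varpi^n$ plus an integral over $\Sigma_{a+\ep}$ involving two derivatives of $u$. It is finite because $t>0$, and it does not depend on $j$. Hence
\begin{equation}\label{bounds}
\int_{X\setminus B}\beta^n\leq C,\qquad\int_{X\cap\{-3j\leq u\leq-2j\}}i\del u\wedge\cp u\wedge\beta^{n-1}\leq Cj.
\end{equation}

By the first bound, $T_s=\Phi_*[\hM_{<a+s}\setminus B]$ is a positive current of finite mass. It is rectifiable, being a limit in mass of images of compact domains. As $\Phi$ has generic rank $n$, the support of $T_s$ is $V_s$.

Let $\chi_j=\chi(u/j)$, where $\chi=0$ on $(-\infty,-3]$ and $\chi=1$ on $[-2,\infty)$. The support of $\chi_j$ in $\overline X$ is compact and disjoint from $B$. For a $(2n-1)$-form $\xi$ with compact support in $U_s$, Stokes' theorem and the Cauchy--Schwarz inequality give
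\[
\Big|\int_{\hM_{<a+s}}\chi_j\,\Phi^*d\xi\Big|^2\leq C\int_Xi\del\chi_j\wedge\cp\chi_j\wedge\beta^{n-1}\cdot\int_{X\setminus B}\beta^n\leq\frac Cj.
\]
So $T_s$ is closed on $U_s$, and we conclude by Fact~\ref{Fking} and \eqref{bounds}.
\end{proof}

\begin{lemma}\label{glue}
Suppose that $V_0$ is not an analytic subset of $\PP^m$. Then there is a filling $Y(\Phi,a)$ containing $\hM_{>a-\ep}$, with the following properties.
\begin{enumerate}
\item[(a)] $\Phi|_S$ extends to a holomorphic map $\nu:Y(\Phi,a)_{<a+\ep}\to\PP^m$ with finite fibres, which sends $Y(\Phi,a)_{\leq a}$ to $V_0$.
\item[(b)] Let $Z$ be a filling containing $\hM_{>a-\ep}$. If $\Phi|_S$ extends to a holomorphic map $q:Z_{<a+\ep}\to\PP^m$ with $q(Z_{\leq a})\subset V_0$, then $Z$ dominates $Y(\Phi,a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V_s=V_{-\ep}\cup\Phi(\overline S\cap\hM_{\leq a+s})$. If $\Phi(S)$ were contained in $V_{-\ep}$, then $V_0=V_{-\ep}$ would be analytic in $U_0\cup U_{-\ep}=\PP^m$. Since $S$ is connected, $\Phi(S)\cap V_{-\ep}$ is therefore nowhere dense in $\Phi(S)$.

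Let $N_s$ be the normalisation of $V_s\cap U_s$. The map $\Phi$ identifies $S$ with an open subset of $N_\ep$. Put $S^+=S\cap\hM_{>a}$ and $U=U_0\cap U_\ep$. The irreducible components of $V_\ep\cap U$ are those of $V_0\cap U$, together with $\Phi(S^+)$. Thus
\[
N_\ep|_U=N_0|_U\sqcup S^+.
\]
Glue $N_\ep$ and $N_0$ along $N_0|_U$. The result $N$ has a map $\nu$ to $\PP^m$ with finite fibres. It is Hausdorff, since two points with the same image lie both in $N_0$ or both in $N_\ep$.

The set $N\setminus S^+$ is closed in $N_\ep$ over $U_\ep$, and it equals $N_0$ over $U_0$. So it is proper over $\PP^m$, hence compact. We now glue $\hM_{>a}$ to $N$ along $S^+$. The result is still Hausdorff, because the points of $N$ over $\Phi(\Sigma_{a+\ep})$ lie in the open set $N_0$, which does not meet $S^+$. Let $Y(\Phi,a)$ be the connected component containing $\hM_{>a}$. It satisfies (a).

In (b), the map $q$ has generic rank $n$ and $Z$ is normal. So $q$ lifts uniquely to $N_\ep$ on $q^{-1}(U_\ep)$, and to $N_0$ on $Z_{<a}\cap q^{-1}(U_0)$. These two open sets cover $Z_{<a+\ep}$, and the lifts agree by uniqueness. The resulting map is the identity on $S$ and sends $Z_{\leq a}$ to $N\setminus S^+$.
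\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{fill}}]
Let $(s_j)_{j\geq0}$ be an orthonormal basis of $\HH$, and define $\Phi$ and $u$ by $s_0,\ldots,s_m$. By Proposition~\ref{sections}(a), $u\to-\infty$ as $\rho\to-\infty$, and $u\leq(n+2)\rho+C$ on $\hM_{\geq0}$, with $C$ independent of $m$.

Fix $a\in\ell\ZZ$ with $a-2\ell\geq\max(a_0,0)$, so large that $c+(n+3)i\del\cp\rho>0$ on $\hM_{\geq a}$. As $m\to\infty$, the function $u$ increases and converges in $C^\infty$ near $\overline S$. So there are constants $C_1$ and $b>a$ such that $v=(n+3)\rho-C_1$ satisfies, for all large $m$,
\begin{equation}\label{uv}
v<u-1\ \text{ on }\overline S,\qquad v>u+1\ \text{ on }\hM_{\geq b}.
\end{equation}
By Proposition~\ref{sections}(b) and compactness, for large $m$ the map $\Phi$ is a holomorphic immersion near $\{a-2\ell\leq\rho\leq b\}$ and embeds $\overline S$. Thus \eqref{hyp} holds.

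Suppose that $V_0$ is analytic in $\PP^m$. Then it is projective, and one of its components contains $\Phi(\hM\setminus B)$. This component has dimension $n$ and lies in no hyperplane, so its degree is at least $m-n+1$. But by Lemma~\ref{mass}, its volume is bounded independently of $m$. We can therefore fix $m$ so large that Lemma~\ref{glue} applies.

Let $Y\to Y(\Phi,a)$ be a resolution by blow-ups with centres over the singular locus, which is compact and disjoint from $S$. Let $q:Y_{<a+\ep}\to\PP^m$ be the map induced by $\nu$. Some divisor supported on the exceptional set is ample relative to the resolution. As $\nu$ has finite fibres, its line bundle has metrics of positive curvature near each fibre of $q$. Patching them by a partition of unity on $\PP^m$, we get a metric whose curvature $\Theta$ is positive on $\ker dq$. Since $q$ is an immersion on $S$, where this bundle is trivial, we can arrange that $\Theta=0$ near $S\cap\hM_{\geq a}$.

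For small $\delta$, the form $q^*\omega_{FS}+\delta\Theta$ is K\"ahler on $Y_{\leq a}$, and it equals $c+i\del\cp u$ near $\Sigma_a$. On $\hM_{\geq a}$ we continue it by $c+i\del\cp\,\widetilde\max(u,v)$, where $\widetilde\max$ is a regularised maximum. By \eqref{uv}, this is the required form $\omega_Y$.

For the last assertion, consider the sections $s_j\otimes\gamma^*s_k$ of $\LL\otimes\gamma^*\LL$. They define the map $\Psi=(\Phi,\Phi\circ\gamma)$, followed by the Segre embedding, and they satisfy \eqref{hyp} at the level $a-\ell$. The set $V_0$ of $\Psi$ projects onto that of $\Phi$ under the second projection, so it is not analytic. Let $Z=Y(\Psi,a-\ell)$.

By Lemma~\ref{glue}(b), applied to the second projection, $Z$ dominates $Y(\Phi\circ\gamma,a-\ell)=Y(\Phi,a)^\gamma$. The first projection, continued by $\Phi$ up to the level $a+\ep$, shows in the same way that $Z$ dominates $Y(\Phi,a)$. Resolving the singularities of $Z$ and the indeterminacies of its maps to $Y$ and $Y^\gamma$ gives the common smooth filling.
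\end{proof}

\section{Cup products}\label{SecCup}

\begin{theorem}\label{cup}
Let $M$ be a compact complex manifold of dimension $n\geq3$ with a non-resonant LCK structure of rank one. Let $x_1,\ldots,x_r\in H^\bullet(M)$ have degrees at most $\max(2,n-2)$ and total degree $2n-1$. Then
\[
[\theta]\cup x_1\cup\cdots\cup x_r=0.
\]
\end{theorem}

The idea is to extend the classes $x_i$ over the filling. Let $(Y,\omega_Y)$ and $b$ be as in Theorem~\ref{fill}. The metric $\omega_Y$ is complete. We extend $\rho$ and $g$ from $\hM_{>b}$ to $Y$, so that the norms $\|\cdot\|_w$ are defined on $Y$. The $L^2$ norm of $\omega_Y$ is denoted by $\|\cdot\|$. On $k$-forms, it is equivalent to $\|\cdot\|_{(k-n)/2}$.

The following lemma is only needed for two-forms on threefolds.

\begin{lemma}\label{hardy}
Let $n=3$, and let $w\in(-1,-\frac12)$ be regular. Then $\|\alpha\|_w\leq C\|\cp\alpha\|_w$ for all compactly supported $(1,0)$-forms $\alpha$ on $Y$.
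\end{lemma}

\begin{proof}
By Corollary~\ref{gap}, the inequality holds if we add to its right hand side the $L^2$ norm of $\alpha$ on a fixed compact set. By ellipticity and Rellich's theorem, it suffices to show that a holomorphic one-form $\alpha$ on $Y$ with $\|\alpha\|_w<\infty$ is zero.

Such a form is $O(\e^{w\rho})$, and it is annihilated by the Laplacian of $\omega_Y$. Let $\chi_N$ be a cut-off function equal to $1$ on $Y_{\leq N-1}$, supported in $Y_{<N}$, with $|d\chi_N|_{\omega_Y}\leq C\e^{-N/2}$. Integration by parts gives
\[
\|\chi_Nd\alpha\|^2\leq C\big\||d\chi_N|_{\omega_Y}\alpha\big\|^2\leq C\e^{(1+2w)N}\to0,
\]
so $\alpha$ is closed.

By Theorem~\ref{generic} and the Fr\"olicher inequality, $b_1(w'\theta)=0$ for generic $w'$. So the chain complex in the proof of Lemma~\ref{cochains} has no summand $A$ in degree one, and $H_1(\hM)$ is annihilated by a polynomial in $\gamma$ whose roots have modulus one. For a loop $z$ in $W$ and large $j$, the periods $\int_{\gamma^jz}\alpha$ satisfy the corresponding recurrence. They tend to zero, so they vanish for large $j$. As $\Sigma_0$ is connected, the translates of finitely many such loops generate the first homology of the end.

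Hence $\alpha=df$ on some $\hM_{\geq s}$, with $f$ holomorphic. Since $\alpha$ decays exponentially, we may assume that $f\to0$ at infinity. Normalise the harmonic function $G$ so that $G\geq1$ on $\Sigma_s$. The maximum principle gives
\[
\log|f|\leq\max_{\Sigma_s}\log|f|+\lambda(G-1)\qquad\text{for all }\lambda>0.
\]
As $G\to0$ at infinity, $f$ vanishes on an open set. So $\alpha=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{cup}}]
Fix $s\in\ell\ZZ$ with $s>b+D$, and put $\Sigma=\Sigma_s$ and $R=R_s$. Let $\chi$ be a smooth function on $Y$, equal to $0$ on $Y_{\leq s}$ and to $1$ on $\hM_{\geq s+\ep}$. Let $x$ be a closed real $k$-form on $M$, with $k\leq\max(2,n-2)$. Then $\zeta=d(\chi x)=d\chi\wedge x$ is a closed form with compact support on $Y$.

Our first aim is to find compactly supported forms $\xi_j$ such that $\zeta_j=\zeta+d\xi_j$ satisfies
\begin{equation}\label{small}
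\|\zeta_j\|\to0\qquad\text{and}\qquad\int_Y\chi\,\zeta_j\wedge y\to0
\end{equation}
for every $(2n-1-k)$-form $y$ of polynomial growth on $\hM$.

\begin{clm}
Such forms exist if $k\leq n-2$.
\end{clm}

Let $y$ be a closed form on $Y$. By Lemma~\ref{cochains}(c), its class on $\Sigma$ is that of a closed form $y'$ on $\hM$. Hence
\begin{equation}\label{primitive}
\int_Y\omega_Y\wedge\zeta\wedge y=\int_\Sigma c\wedge x\wedge y'=0,
\end{equation}
because the last integral can be computed on a level where $c$ is exact.

Let $L=\omega_Y\wedge\cdot$ and let $\Lambda$ be its adjoint. These operators are bounded and commute with the Laplacian, and $\Lambda L$ is invertible in degree $k+1\leq n-1$. So every $L^2$ harmonic $(k+1)$-form can be written as $\Lambda L\eta$, with $\eta$ harmonic and $L^2$. By completeness, $*L\eta$ is closed. Thus $\langle\zeta,\Lambda L\eta\rangle=\langle L\zeta,L\eta\rangle=0$ by \eqref{primitive}.

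Being closed and orthogonal to the harmonic forms, $\zeta$ is an $L^2$ limit of differentials of compactly supported forms. This gives the first part of \eqref{small}. The second part follows, since a form of polynomial growth and of degree $2n-1-k>n$ is $L^2$ on the end.

\begin{clm}
Such forms exist if $n=3$ and $k=2$.
\end{clm}

For large $N\in\ell\ZZ$, let $E(N)$ be the infimum of $\|\zeta+d\xi\|^2$ over the forms $\xi$ with compact support in $Y_{<N}$. A three-form of polynomial growth has norm $O(N^C)$ on $\{s\leq\rho\leq N\}$. So it suffices to show that $E(N)$ decays exponentially.

Replacing $\chi$ by a function of $\rho$ with slope $O(1/N)$ shows that $E(N)=O(1/N)$. It is therefore enough to prove
\begin{equation}\label{step}
|E(N)-E(N+\ell)|\leq C\e^{-\delta N}.
\end{equation}

By Hodge theory on manifolds with boundary \cite{sc}, $E(N)=\|\eta\|^2$, where $\eta$ is the closed and coclosed representative of $[\zeta]\in H^3(Y_{\leq N},\Sigma_N)$ whose pull-back to $\Sigma_N$ is zero. We first show that $\eta$ is almost primitive far from the boundary.

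The form $\alpha=(\Lambda\eta)^{1,0}$ satisfies $\cp^*\cp\alpha=0$ and $\|\alpha\|\leq C$. With $\chi_N$ and $w$ as in Lemma~\ref{hardy}, integration by parts gives $\|\cp(\chi_N\alpha)\|^2\leq C\e^{-N}$. Therefore
\[
\|\chi_N\alpha\|^2_w\leq C\|\cp(\chi_N\alpha)\|_w^2\leq C\e^{-(1+2w)N}\|\cp(\chi_N\alpha)\|^2\leq C\e^{-2(1+w)N}.
\]
On one-forms supported in $Y_{\leq N/2}$, we have $\|\cdot\|^2\leq C\e^{(1+w)N}\|\cdot\|_w^2$. Hence
\begin{equation}\label{almost}
\|\Lambda\eta\|^2_{L^2(Y_{\leq N/2})}\leq C\e^{-(1+w)N}.
\end{equation}

Now give $Y^\gamma$ the metric $\e^{-\ell}\omega_Y$, which on $\hM$ is again $\omega+O(\e^{t\rho})$. Let $*'$ and $\Lambda'$ be its operators, and let $\eta'$ be the corresponding representative of $[\zeta]$ on $Y^\gamma_{\leq N}=Y_{\leq N+\ell}$. It also satisfies \eqref{almost}. Since $x$ is $\gamma$-invariant and the norm of three-forms is invariant under scaling, $\|\eta'\|^2=E(N+\ell)$.

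Pull all these forms back to a smooth filling $Z$ dominating $Y$ and $Y^\gamma$. Both $\eta$ and $\eta'$ represent $[\zeta]\in H^3(Z_{\leq N},\Sigma_N)$, and $*\eta$ and $*'\eta'$ are closed. Thus
\begin{equation}\label{diff}
E(N)-E(N+\ell)=\int\zeta\wedge(*\eta-*'\eta')=\int_{Z_{\leq N}}(\eta'\wedge*\eta-\eta\wedge*'\eta').
\end{equation}

On $\{N/2\leq\rho\leq N\}$, the last integrand equals $\eta\wedge(*-*')\eta'$, and the two metrics agree up to a relative error $O(\e^{-(1-t)N/2})$. So this part of the integral is $O(\e^{-\delta N})$.

On primitive three-forms, the Hodge star of any Hermitian metric is the operator $J$ induced by the complex structure, up to a universal sign. Moreover, $\eta'\wedge J\eta=\eta\wedge J\eta'$. So on $Z_{\leq N/2}$ the integrand is a sum of two terms, one bilinear in $(\eta',\Lambda\eta)$ and one bilinear in $(\eta,\Lambda'\eta')$. On $\{s\leq\rho\leq N/2\}$, its integral is $O(\e^{-\delta N})$ by \eqref{almost}. On the fixed compact set $Z_{\leq s}$, the same bound holds: all four forms are harmonic on $Y$ or on $Y^\gamma$, so interior estimates turn their $L^2$ bounds into uniform ones. This proves \eqref{step}, and the claim.

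\begin{clm}
There is a closed form $\hat x$ on $Y_{\leq s+D}$ with $\int_\Sigma(\hat x-x)\wedge y=0$ for all $y\in R$.
\end{clm}

On the compact manifold with boundary $Y_{\leq s+D}$, the operator $d$ has closed range \cite{sc}. So the exact forms $\zeta_j=d(\chi x+\xi_j)$ have there smooth primitives $\tau_j$ which tend to zero in $L^2$. The forms $\hat x_j=\chi x+\xi_j-\tau_j$ are closed.

By Lemma~\ref{cochains}(b), we can represent a class in $R$ by a closed form $y$ of polynomial growth. Applying Stokes' theorem to $\chi(\chi x+\xi_j)\wedge y$, we find
\[
\int_\Sigma\hat x_j\wedge y=\int d\chi\wedge\hat x_j\wedge y=\int_\Sigma x\wedge y-\int_Y\chi\,\zeta_j\wedge y-\int d\chi\wedge\tau_j\wedge y.
\]
By \eqref{small}, this tends to $\int_\Sigma x\wedge y$. The image of $H^k(Y_{\leq s+D})$ in the finite-dimensional space $R^*$ is closed, and the claim follows.

\medskip

Apply Claim~3 to each $x_i$. By Lemma~\ref{cochains}(c), the restrictions to $\Sigma$ of all the $x_i$ and $\hat x_i$ lie in the ring $R$. We can therefore replace the factors one at a time, and we get
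\[
\int_\Sigma x_1\wedge\cdots\wedge x_r=\int_\Sigma\hat x_1\wedge\cdots\wedge\hat x_r=0,
\]
since $\Sigma$ bounds $Y_{\leq s}$. The image of $\Sigma$ in $M$ is Poincar\'e dual to $\pm[\theta]/\ell$, and the theorem follows.
\end{proof}

\begin{remark}
The hypothesis $n\geq3$ is needed. A primary Kodaira surface has a non-resonant LCK structure of rank one for which $[\theta]\cup H^1\cup H^2\neq0$.
\end{remark}

\section{LCK metrics on K\"ahler homotopy types}\label{SecMain}

\begin{theorem}\label{main}
Let $M$ be a compact complex manifold of dimension $n\geq2$ with a strict LCK structure $(\Omega,\theta)$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] the structure has rank one;
\item[(b)] $H^{0,2}(M,L_\theta)=0$;
\item[(c)] $[\theta]$ is not isolated among the Lee classes of LCK metrics on $M$ which lie on the ray $\RR_{>0}[\theta]$.
\end{enumerate}
Then $M$ is not homotopy equivalent to a compact K\"ahler manifold.
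\end{theorem}

\begin{proof}
Suppose that it is. If $n=2$, then $b_1(M)$ is even, so $M$ admits a K\"ahler metric \cite{bu}. This contradicts Vaisman's theorem \cite{v80}. Let now $n\geq3$.

In case (a), the structure is non-resonant by Lemma~\ref{jump}. Let $h\in H^2(M)$ correspond to a K\"ahler class under the homotopy equivalence. By the hard Lefschetz theorem, there is $x\in H^1(M)$ with $[\theta]\cup x\cup h^{n-1}\neq0$. This contradicts Theorem~\ref{cup}.

In case (b), we deform the structure to one of rank one. Let $V$ be as in Lemma~\ref{jump}, and represent it by a finite-dimensional space of closed forms containing $\theta$. Write $\Omega=\alpha+d_\theta\beta$, with $\alpha$ harmonic for $d_\theta$. As $b_2(\theta')$ is constant for $\theta'\in V$ near $\theta$, the spaces of $d_{\theta'}$-harmonic two-forms vary continuously. So there are real $d_{\theta'}$-closed forms $\Omega'=\alpha'+d_{\theta'}\beta$ which converge smoothly to $\Omega$ as $\theta'\to\theta$.

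The form $(\Omega')^{0,2}$ is $\cp_{\theta'}$-closed and tends to zero. By (b), the Laplacian of $\cp_{\theta'}$ on $(0,2)$-forms has a uniformly bounded inverse for $\theta'$ near $\theta$. Thus $(\Omega')^{0,2}=\cp_{\theta'}\tau$, with $\tau\to0$ smoothly. For $\theta'$ close to $\theta$, the form $\Omega'-d_{\theta'}(\tau+\overline\tau)$ is positive, of type $(1,1)$ and $d_{\theta'}$-closed. It is therefore LCK with Lee form $\theta'$. Rational classes are dense in $V$, so we are reduced to (a).

In case (c), Theorem~\ref{generic} shows that some Lee class on the ray satisfies (b).
\end{proof}

\end{document}
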